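\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\title{A linear stable range for moduli spaces of curves\\ with level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{corthree}{Corollary 3}
\newtheorem*{corfour}{Corollary 4}
\newtheorem*{thmind}{Theorem \ref{thm:induced}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{stepone}{Step 1 (Generators of $M$)}
\newtheorem*{steptwo}{Step 2 (Generators of $\mathcal I$)}
\newtheorem*{stepthree}{Step 3 (Tameness of free modules)}
\newtheorem*{stepfour}{Step 4 (Tameness of $M$)}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
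\newcommand{\M}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\circledast}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\gr}{gr}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\begin{document}
\maketitle

\begin{abstract}
Let $\M_g[\ell]$ be the moduli space of genus $g$ curves with a level $\ell$ structure. We prove that $\M_g[\ell]$ and $\M_g$ have the same rational homology in degree $k$ as soon as $g\geq 11k+3$, for every $\ell\geq 2$. The same holds with any number of marked points and boundary components. This replaces Putman's quadratic range $g\geq 2k^2+7k+2$ by a linear one, which is the best possible order of growth.

The proof adapts Church's \emph{monotonicity} from the symmetric groups to the finite groups $\Sp_{2g}(\Z/\ell)$. We build the chains on the level $\ell$ mapping class group out of induced representations, prove that these are monotone, and deduce that in a linear range no homology class dies when a handle is added.
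\end{abstract}

\section{Introduction}

\para{Level structures} Let $\Mod_{g,p}^b$ be the mapping class group of an oriented genus $g$ surface with $p$ punctures and $b$ boundary components. Each puncture and each boundary point is fixed, and we omit $p$ or $b$ when it is zero. Fix $\ell\geq 2$. The action on the mod $\ell$ homology of the capped-off surface gives a surjection onto
\[G_g=\Sp_{2g}(\Z/\ell),\]
whose kernel is the \emph{level $\ell$ subgroup} $\Mod_{g,p}^b[\ell]$. The quotient of Teichm\"uller space by $\Mod_g[\ell]$ is the moduli space $\M_g[\ell]$ of complex curves $C$ with a symplectic basis of $H_1(C;\Z/\ell)$.

Harer \cite{Har} showed that $H_k(\Mod_g)$ is independent of $g$ once $g$ exceeds a linear function of $k$, and Madsen--Weiss \cite{MaW} identified the stable rational cohomology as $\Q[\kappa_1,\kappa_2,\ldots]$. For the level subgroups, the transfer shows that the map
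\begin{equation}\label{eq:compare}
H_k(\Mod_{g,p}^b[\ell];\Q)\longrightarrow H_k(\Mod_{g,p}^b;\Q)
\end{equation}
is the projection to the $G_g$--coinvariants. So it is always surjective, and it is an isomorphism exactly when $G_g$ acts trivially on its source.

\para{Previous work} Hain \cite{Hai} proved that \eqref{eq:compare} is an isomorphism for $k=1$ and $g\geq 3$. Putman \cite{P1} treated $k=2$ for closed surfaces with $g\geq 5$. In higher degrees, Putman--Sam \cite{PS} proved a finite generation theorem for the homology of $\Mod_g^1[\ell]$, with no explicit range. Miller--Wilson \cite{MiW} made this effective for rational coefficients and prime $\ell$, with bounds exponential in $k$. Putman \cite{P2} then proved that \eqref{eq:compare} is an isomorphism for $g\geq 2k^2+7k+2$.

This is the best general range we know of. It leaves open whether the level subgroups stabilize in a linear range, as the full mapping class groups do. We show here that they do.

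\para{Our approach} Suppose that $b\geq 1$. Adding a handle then gives maps
\[H_k(\Mod_g^b[\ell];\Q)\to H_k(\Mod_{g+1}^b[\ell];\Q),\]
and by Putman's theorem the groups far out in this sequence carry the trivial action. A nontrivial representation can therefore occur in genus $g$ only if it is killed later. We need a reason why nothing is killed once $g$ is linearly large in $k$.

Church \cite{Ch} introduced monotonicity, a strong form of injectivity for sequences of $S_n$--representations, in his work on configuration spaces. He proved that sequences of induced representations are monotone, and that monotonicity and stability pass together through a spectral sequence, with a range that does not deteriorate from page to page. We follow this plan with $G_n$ in place of $S_n$.

\para{Weight and monotonicity} Let $E_n=(\Z/\ell)^{2n}$ with its standard symplectic form. We regard $E_a\subset E_n$ as the span of the first $a$ hyperbolic pairs, and $G_m\times G_n$ as the block diagonal subgroup of $G_{m+n}$. Let $G_{n,a}\cong G_{n-a}$ be the subgroup of $G_n$ fixing $E_a$ pointwise; for $a\geq n$ we put $G_{n,a}=1$. If $V_n$ is a representation of $G_n$ over $\Q$, write $\Phi_aV_n$ for its $G_{n,a}$--coinvariants.

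A \emph{consistent sequence} $\{V_n\}$ consists of such representations together with maps $\phi_n\colon V_n\to V_{n+1}$ that are equivariant for $G_n=G_n\times 1\subset G_{n+1}$. These induce maps $\Phi_aV_n\to\Phi_aV_{n+1}$. We use Church's notion in the coinvariant form given to it by Church--Ellenberg--Farb \cite{CEF}.

\begin{definition}
A representation of $G_n$ has \emph{weight at most $t$} if each of its irreducible subrepresentations contains a nonzero vector fixed by $G_{n,\lfloor t\rfloor}$. A consistent sequence is \emph{$a$--monotone for $n\geq N$} if $\Phi_aV_n\to\Phi_aV_{n+1}$ is injective for all $n\geq N$. It is \emph{$a$--stable for $n\geq N$} if these maps are bijective.
\end{definition}

\para{Homology of level subgroups} Our first theorem does not use Putman's result, and its weight bound holds in every genus.

\begin{thmone}
Fix $\ell\geq 2$, $b\geq 1$ and $k\geq 0$, and let $V_g=H_k(\Mod_g^b[\ell];\Q)$. Every $V_g$ has weight at most $\frac72k$. For each $a\geq 0$, the sequence $\{V_g\}$ is $a$--stable, and in particular $a$--monotone, for $g\geq 2a+\frac72(k+1)$.
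\end{thmone}

The weight bound says that $a=\lfloor\frac72k\rfloor$ is enough to detect every class. Because $a$ and $k$ enter the range additively, this choice still gives a range linear in $k$.

\para{Applications to moduli spaces} Combining Theorem~1 with Putman's description of the limit gives the main result.

\begin{thmtwo}
For all $\ell\geq 2$ and $p,b,k\geq 0$, the map $H_k(\Mod_{g,p}^b[\ell];\Q)\to H_k(\Mod_{g,p}^b;\Q)$ is an isomorphism for $g\geq 11k+3$.
\end{thmtwo}

\begin{corthree}
For every $\ell\geq2$, the map $\Q[\kappa_1,\kappa_2,\ldots]\to H^*(\M_g[\ell];\Q)$ is an isomorphism in degrees at most $(g-3)/11$.
\end{corthree}

\begin{corfour}
Let $g\geq 11k+3$. Every finite-index subgroup of $\Mod_g$ that contains the Torelli group has the same $k$th rational homology as $\Mod_g$. If $V$ is a nontrivial irreducible representation of $\Sp_{2g}(\Z)$ over $\Q$ with finite image, then $H_k(\Mod_g;V)=0$.
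\end{corfour}

\para{Bounds on the stable range} The range of Theorem~2 is better than $2k^2+7k+2$ for every $k\geq 3$. No sublinear range is possible. Indeed, $H_{4g-5}(\Mod_g;\Q)=0$ for $g\geq2$ \cite{CFP,MSS}, whereas Fullarton--Putman \cite{FP} showed that $H_{4g-5}(\Mod_g[\ell];\Q)$ is very large.

\para{Outline of proof} In \cite{Ch} the induced representations come from the Leray spectral sequence of an inclusion of spaces. Here we produce them algebraically. The chains on the groups $\Mod_g^1[\ell]$ form an algebra $\cR$, which maps onto the algebra $\cA=H_0(\cR)$. Free $\cA$--modules are exactly the sequences of induced representations. We show that the kernel of $\cR\to\cA$ is built from free $\cR$--modules whose generators have degree $d\geq 1$ and genus at most $\frac72d$. By induction on the degree, any property of induced representations that survives long exact sequences then passes to $\cR$, at a cost of $\frac72$ in the genus for each degree.

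The idea of comparing a family of groups with a quotient family through such a cell structure comes from Miller--Patzt--Petersen--Randal-Williams \cite{MPPRW}, who applied it to algebraic representations of arithmetic groups. It grew out of the cellular methods of Galatius--Kupers--Randal-Williams \cite{GKRW}. Our way of bounding the cells by means of destabilization complexes follows Randal-Williams \cite{RW}. We prove the forms of these arguments that we need. Gan--Li \cite{GL} had earlier reached a linear range for congruence subgroups of general linear groups, also by working with chains rather than homology.

\para{Monotonicity of induced representations} The representation-theoretic input is a symplectic analogue of Church's theorem on induced representations. For a representation $W$ of $G_m$, put $I_n(W)=\Ind_{G_m\times G_{n-m}}^{G_n}W\boxtimes\Q$.

\begin{thmind}
Each $I_n(W)$ has weight at most $m$. The sequence $\{I_n(W)\}$ is $a$--monotone for $n\geq a$ and $a$--stable for $n\geq 2a+m$.
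\end{thmind}

For prime $\ell$, results of this kind are due to Miller--Wilson \cite{MiW}. We give a direct proof for all $\ell$ in Section~\ref{sec:induced}.

\para{Shortcomings} Theorem~2 improves the range in Putman's theorem but does not reprove it, since we use his result for $g\gg k$. We do not expect the constant $11$ to be optimal. The method relies on the exactness of coinvariants, so it says nothing about integral homology. Finally, when $p+b\geq 2$, Putman works with a smaller group than ours, namely the kernel of the action on the mod $\ell$ homology of the uncapped surface. We do not obtain a linear range for that group.

\section{Monotonicity and modules}\label{sec:modules}

From now on homology has rational coefficients, and representations are over $\Q$ and may be infinite-dimensional. Since $G_n$ is finite, its representations are semisimple and each functor $\Phi_a$ is exact. Having weight at most $t$ is a condition on irreducible constituents, so it passes to subrepresentations, quotients, direct sums and extensions.

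\subsection{Monotone sequences}

The following proposition lets us pull information back from the limit.

\begin{proposition}\label{prop:pullback}
Suppose that every $V_n$ has weight at most $a$, and that $\{V_n\}$ is $a$--monotone for $n\geq N$. Then $\phi_n$ is injective for $n\geq N$. If moreover $G_n$ acts trivially on $V_n$ for all large $n$, then it acts trivially for all $n\geq N$.
\end{proposition}

\begin{proof}
Let $n\geq N$ and $U=\ker\phi_n$. By exactness, $\Phi_aU$ is a subspace of $\Phi_aV_n$. It maps to zero in $\Phi_aV_{n+1}$, so $\Phi_aU=0$ by monotonicity. But $U$ has weight at most $a$, so $U=0$. It follows that $V_n$ embeds $G_n$--equivariantly in $V_{n'}$ for every $n'\geq n$, which gives the second claim.
\end{proof}

\subsection{Induced representations}

For a representation $W$ of $G_m$ and $n\geq m$, let
\[I_n(W)=\Q[G_n]\otimes_{G_m\times G_{n-m}}(W\boxtimes\Q),\]
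and let $I_n(W)=0$ for $n<m$. The inclusions $\Q[G_n]\subset\Q[G_{n+1}]$ make this a consistent sequence. The proof of the next theorem is deferred to Section~\ref{sec:induced}.

\begin{theorem}\label{thm:induced}
Each $I_n(W)$ has weight at most $m$. The sequence $\{I_n(W)\}$ is $a$--monotone for $n\geq a$ and $a$--stable for $n\geq 2a+m$.
\end{theorem}

\subsection{Modules and their generators}

A \emph{graded complex} $U$ is a sequence $(U_n)_{n\geq0}$ in which $U_n$ is a nonnegatively graded chain complex of $G_n$--representations. We call $n$ the \emph{genus} and reserve the word \emph{degree} for the homological grading. We write $U[d]$ for $U$ with its degrees raised by $d$. A representation of $G_m$ is regarded as a graded complex concentrated in genus $m$ and degree $0$.

Graded complexes form a monoidal category under
\[(U\ot U')_n=\bigoplus_{i+j=n}\Ind_{G_i\times G_j}^{G_n}U_i\boxtimes U'_j.\]
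The unit $\one$ is the representation $\Q$ of $G_0$. The product is exact in each variable, and $H_*(U\ot U')=H_*(U)\ot H_*(U')$.

Let $\cR$ be an associative unital algebra in this category with $\cR_0=\Q$, and let $\cR_+$ be its part of positive genus. For a right module $N$ and a left module $L$ we have the bar complex
\[B(N,L)=\bigoplus_{s\geq 0}N\ot\cR_+^{\ot s}\ot L\,[s]\]
with its usual differential. In each genus this is a finite sum. It preserves short exact sequences and quasi-isomorphisms in each variable. The usual contracting homotopies show that $B(N,\cR)\to N$ and $B(\cR,L)\to L$ are quasi-isomorphisms.

The \emph{generators} of $N$ are the $G_m$--representations
\[X_{m,d}(N)=H_d\big(B(N,\one)_m\big).\]
The next lemma explains the name.

\begin{lemma}\label{lem:cells}
Every right module $N$ is quasi-isomorphic to a right module with an increasing filtration, finite in each genus, whose $m$th quotient is quasi-isomorphic to $\bigoplus_d X_{m,d}(N)\ot\cR\,[d]$.
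\end{lemma}

\begin{proof}
Filter $B(N,\cR)$ by the genus of the factor $N\ot\cR_+^{\ot s}$. The right action preserves this genus. So do all terms of the differential except the last face, which lowers it. We therefore have a filtration by right submodules, and its $m$th quotient is $B(N,\one)_m\ot\cR$. By semisimplicity, $B(N,\one)_m$ is equivariantly homotopy equivalent to its homology.
\end{proof}

To bound the generators we may replace $\one$ by a module that is easier to compute with.

\begin{lemma}\label{lem:test}
Let $L$ be a left module with $L_0=\Q$ and $H_d(L_n)=0$ for $n>2d$. Let $e\geq 0$, and suppose that $H_d(B(N,L)_n)=0$ for $n>2d+e$. Then $X_{n,d}(N)=0$ for $n>2d+e$.
\end{lemma}

\begin{proof}
We use induction on $n$. Let $L_{\geq i}\subset L$ be the submodule of elements of genus at least $i$. Since $L/L_{\geq 1}=\one$, there is an exact sequence
\[H_d\big(B(N,L)_n\big)\to X_{n,d}(N)\to H_{d-1}\big(B(N,L_{\geq 1})_n\big).\]
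Assume that $n>2d+e$, so that the left term vanishes. The ideal $\cR_+$ acts by zero on $L_{\geq i}/L_{\geq i+1}$. Hence $B(N,L_{\geq 1})_n$ has a finite filtration with quotients $B(N,\one)_{n-i}\ot L_i$ for $1\leq i\leq n$. In degree $d-1$ the homology of such a quotient is the sum of the terms
\[X_{n-i,d'}(N)\ot H_{d''}(L_i),\qquad d'+d''=d-1.\]
If one of these is nonzero, then $n-i\leq 2d'+e$ by induction and $i\leq 2d''$ by hypothesis. This gives $n\leq 2d-2+e$, a contradiction. So the right term vanishes too.
\end{proof}

\subsection{Passing monotonicity through filtrations}

Fix an element $\sigma\in\cR_1$ of degree $0$. On any right module $N$, multiplication by $\sigma$ is a $G_n$--equivariant chain map $N_n\to N_{n+1}$, so each $\{H_j(N_n)\}$ is a consistent sequence. Let $D_a(N)_n$ be the mapping cone of $\Phi_aN_n\to\Phi_aN_{n+1}$. Since $\Phi_a$ is exact, we have an exact sequence
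\begin{equation}\label{eq:cone}
H_{j+1}(D_a(N)_n)\to\Phi_aH_j(N_n)\to\Phi_aH_j(N_{n+1})\to H_j(D_a(N)_n).
\end{equation}
Thus the cone records monotonicity in one degree together with surjectivity in the next. This is the combination that survives a spectral sequence, as in \cite[\S3.4]{Ch}.

\begin{definition}
A right module $N$ is \emph{$t$--tame in degree $j$} if both of the following hold:
\begin{enumerate}
\item $H_j(N_n)$ has weight at most $t$ for all $n$;
\item $H_j(D_a(N)_n)=0$ for all $a\geq 0$ and all $n\geq 2a+t$.
\end{enumerate}
\end{definition}

This property is preserved by quasi-isomorphisms and direct sums, and it becomes weaker as $t$ increases.

\begin{proposition}\label{prop:tame}
\begin{enumerate}
\item[(a)] If $0\to N'\to N\to N''\to 0$ is exact and $N'$ and $N''$ are $t$--tame in degree $j$, then so is $N$.
\item[(b)] If $X_{m,d}(N)\ot\cR$ is $t$--tame in degree $j-d$ for all $m$ and all $d\leq j$, then $N$ is $t$--tame in degree $j$.
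\end{enumerate}
\end{proposition}

\begin{proof}
Both $N\mapsto N_n$ and $N\mapsto D_a(N)_n$ preserve short exact sequences, so (a) follows from the long exact sequences in homology. For (b), apply (a) repeatedly to the filtration of Lemma~\ref{lem:cells}. For a given $n$ only the quotients with $m\leq n+1$ play a role, and summands with $d>j$ contribute nothing in degree $j$.
\end{proof}

\section{Surfaces with boundary}\label{sec:main}

This section proves Theorem~1. Fix $\ell\geq 2$ and $b\geq 1$.

\subsection{Outline of proof}

In Section~\ref{sec:chains} we construct an algebra $\cR$ and a right module $M$ with
\[H_*(\cR_n)=H_*(\Mod_n^1[\ell]),\qquad H_*(M_n)=H_*(\Mod_n^b[\ell]).\]
The algebra $\cR$ maps onto the algebra $\cA$ that has the trivial representation in each genus, and we call the kernel $\cI$. The first two steps bound generators.

\begin{stepone}
We have $X_{m,d}(M)=0$ for $m>2d$.
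\end{stepone}

\begin{steptwo}
We have $X_{m,d}(\cI)=0$ if $d=0$ or if $m>\frac72d$.
\end{steptwo}

Step 2 allows us to pass from induced representations to free $\cR$--modules.

\begin{stepthree}
For every representation $W$ of $G_r$ and every $j\geq0$, the module $W\ot\cR$ is $(r+\frac72j)$--tame in degree $j$.
\end{stepthree}

Steps 1 and 3 together give the last step, which contains Theorem~1.

\begin{stepfour}
For every $j\geq0$, the module $M$ is $\frac72j$--tame in degree $j$.
\end{stepfour}

\subsection{Chains on the level subgroups}\label{sec:chains}

\para{Three families of groups} Let $\Sigma_n$ be the rectangle $[0,n]\times[0,1]$ with a handle attached inside each unit square. Let $\Gamma_n=\Mod_n^1$ be its mapping class group, with $\Gamma_0=1$. Placing rectangles side by side gives associative homomorphisms $\Gamma_m\times\Gamma_n\to\Gamma_{m+n}$. We obtain a model for $\Mod_n^b$ by gluing a fixed planar surface with $b$ boundary components to the left edge of $\Sigma_n$.

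Let $\Lambda$ be any one of the three families
\[\Lambda_n=\Gamma_n,\qquad\Lambda_n=\Mod_n^b,\qquad\Lambda_n=G_n.\]
In each case there are associative homomorphisms $\Lambda_m\times\Gamma_n\to\Lambda_{m+n}$, written $(\lambda,\gamma)\mapsto\lambda\times\gamma$, and surjections $\Lambda_n\to G_n$ compatible with them. The map $\lambda\mapsto\lambda\times1$ is injective (for surfaces see \cite[Chapter 3]{FM}), and we use it to regard $\Lambda_m$ as a subgroup of $\Lambda_{m+n}$.

\para{The algebra and its modules} For a group $H$, let $P(H)$ be the normalized chain complex of the simplicial set whose $q$--simplices are $H^{q+1}$. It is a free resolution of $\Q$ by left $\Q[H]$--modules. Define
\[M^\Lambda_n=\Q[G_n]\otimes_{\Lambda_n}P(\Lambda_n),\]
with $G_n$ acting on the left. By Shapiro's lemma, $H_*(M^\Lambda_n)$ is the homology of $\ker(\Lambda_n\to G_n)$ with its conjugation action.

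The Eilenberg--Zilber shuffle map is natural and associative. Together with block sum it gives associative products $M^\Lambda\ot M^\Gamma\to M^\Lambda$. So $\cR=M^\Gamma$ is an algebra with $\cR_0=\Q$, and each $M^\Lambda$ is a right $\cR$--module. We write $M$ for the module attached to $\Lambda_n=\Mod_n^b$. Let $\sigma=1\otimes(1)\in\cR_1$. Multiplication by $\sigma$ is induced by $\Lambda_n\subset\Lambda_{n+1}$, so on the homology of $M$ it is the map that adds a handle.

Let $\cA$ be the algebra with $\cA_n=\Q$ in degree $0$ for all $n$, whose products are the multiplication of $\Q$. The augmentations give a surjection of algebras $\cR\to\cA$ that is an isomorphism on $H_0$. Let $\cI$ be its kernel. The augmentations also give a quasi-isomorphism of right $\cR$--modules $M^G\to\cA$. For a representation $W$ of $G_r$, the definitions give an equality of consistent sequences
\begin{equation}\label{eq:freeA}
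\{(W\ot\cA)_n\}=\{I_n(W)\}.
\end{equation}

\para{Destabilization complexes} We recall a construction of Randal-Williams--Wahl \cite{RWW}. The braid group on $j$ strands maps to $\Gamma_j$ by braiding the handles, and a braid acts on $E_j$ by permuting the hyperbolic pairs. For $1\leq i\leq j$, let $\beta_{j,i}\in\Gamma_j$ be the standard braid that moves the first handle to position $i$ and keeps the others in order.

There is a semisimplicial set $Y_n^\Lambda$ whose $(j-1)$--simplices, for $1\leq j\leq n$, are the cosets $\Lambda_n/\Lambda_{n-j}$. Its faces are
\[\lambda\Lambda_{n-j}\longmapsto\lambda\,(1\times\beta_{j,i})\,\Lambda_{n-j+1},\qquad 1\leq i\leq j.\]
Let $T_n^\Lambda$ be its augmented chain complex, graded so that $\Q[\Lambda_n/\Lambda_{n-j}]$ lies in degree $j$ for $0\leq j\leq n$. We need two known connectivity theorems.

\begin{theorem}\label{thm:conn}
\begin{enumerate}
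\item[(a)] If $\Lambda_n=\Mod_n^b$ with $b\geq1$, then $Y_n^\Lambda$ is $\frac{n-3}2$--connected. Hence $H_d(T_n^\Lambda)=0$ for $n>2d$.
\item[(b)] If $\Lambda_n=G_n$, then $Y_n^\Lambda$ is $\frac{n-4}2$--connected. Hence $H_d(T_n^\Lambda)=0$ for $n>2d+1$.
\end{enumerate}
\end{theorem}

In case (a), a simplex is an isotopy class of disjoint handles tethered to an interval in the boundary. This is the complex of tethered chains, whose connectivity is due to Hatcher--Vogtmann \cite{HV}; see \cite[\S5.6]{RWW} for the identification.

In case (b), a simplex is a sequence of mutually orthogonal hyperbolic pairs in $E_n$, and the faces omit one pair. Mirzaii--van der Kallen \cite[Theorem 7.4]{MvdK} proved that over a ring of unitary stable rank $u$ this complex is $\frac{n-u-3}2$--connected. The semilocal ring $\Z/\ell$ has $u=1$.

\subsection{Generators of $M$ and $\cI$ (Steps 1 and 2)}

Define
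\[L_n^\Lambda=\Q[G_n]\otimes_{\Lambda_n}\big(P(\Lambda_n)\otimes T_n^\Lambda\big),\]
where $\Lambda_n$ acts diagonally on the right-hand factors, and put $L=L^\Gamma$. The homology of $L_n^\Lambda$ is the homology of $\ker(\Lambda_n\to G_n)$ with coefficients in the complex $T_n^\Lambda$. So it vanishes in the ranges of Theorem~\ref{thm:conn}. In particular $H_d(L_n)=0$ for $n>2d$. We also have $L_0=\Q$.

Consider the map
\[T_n^\Gamma\to T_{m+n}^\Lambda,\qquad\gamma\Gamma_{n-j}\mapsto(1\times\gamma)\Lambda_{m+n-j}.\]
It is a chain map, because the faces involve only the last $j$ handles. It is equivariant for $\Lambda_m\times\Gamma_n$, where $\Lambda_m$ acts trivially on the source, because $\Lambda_m$ commutes with $1\times\gamma$ and lies in $\Lambda_{m+n-j}$. Combining it with the shuffle map gives associative products $M^\Lambda\ot L\to L^\Lambda$. Thus $L$ is a left $\cR$--module, and there is a map $B(M^\Lambda,L)\to L^\Lambda$.

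\begin{lemma}\label{lem:compute}
The map $B(M^\Lambda,L)\to L^\Lambda$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Filter $L$ and $L^\Lambda$ by the degree $j$ in $T$. The products respect these filtrations, which are finite in each genus. It therefore suffices to treat the maps $B(M^\Lambda,\gr_jL)\to\gr_jL^\Lambda$. For $n\geq j$ we have
\[\gr_jL_n^\Lambda=\Q[G_n]\otimes_{\Lambda_{n-j}}P(\Lambda_n)\,[j].\]
Let $F_j$ be the representation $\Q[G_j]$, placed in genus $j$ and degree $j$. The formula $x\mapsto x\otimes(1)$ maps $F_j$ to the cycles of $\gr_jL_j$. Multiplication then gives a map
\[\psi^\Lambda\colon M^\Lambda\ot F_j\to\gr_jL^\Lambda.\]
In genus $n\geq j$ this is, up to sign, the shift by $j$ of the inclusion
\[\Q[G_n]\otimes_{\Lambda_{n-j}}P(\Lambda_{n-j})\to\Q[G_n]\otimes_{\Lambda_{n-j}}P(\Lambda_n).\]
Both $P(\Lambda_{n-j})$ and $P(\Lambda_n)$ are free resolutions of $\Q$ over $\Q[\Lambda_{n-j}]$. In genus $n<j$ both sides of $\psi^\Lambda$ are zero. So $\psi^\Lambda$ is a quasi-isomorphism.

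The map $\psi^\Gamma$ is a map of left $\cR$--modules, and associativity shows that the square
\[\begin{array}{ccc}
B(M^\Lambda,\cR\ot F_j)&\longrightarrow&B(M^\Lambda,\gr_jL)\\
\big\downarrow&&\big\downarrow\\
M^\Lambda\ot F_j&\longrightarrow&\gr_jL^\Lambda
\end{array}\]
commutes. The horizontal maps and the left map are quasi-isomorphisms, so the right map is one as well.
\end{proof}

\begin{proof}[Proof of Step 1]
By Lemma~\ref{lem:compute} and Theorem~\ref{thm:conn}(a), we have $H_d(B(M,L)_n)=0$ for $n>2d$. Now apply Lemma~\ref{lem:test} with $e=0$.
\end{proof}

\begin{proof}[Proof of Step 2]
Apply the same argument to $M^G$, using Theorem~\ref{thm:conn}(b) and $e=1$. Since $M^G$ is quasi-isomorphic to $\cA$, we obtain $X_{m,d}(\cA)=0$ for $m>2d+1$.

We have $\cI_0=0$, so $\cI$ has no generators in genus $0$. For $m\geq1$ the complex $B(\cR,\one)_m$ is acyclic, so the sequence $0\to\cI\to\cR\to\cA\to0$ gives $X_{m,d}(\cI)\cong X_{m,d+1}(\cA)$. Therefore
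\[X_{m,d}(\cI)=0\qquad\text{for }m>2d+3.\]
This proves the claim for $d\geq2$, where $2d+3\leq\frac72d$.

For $d\leq 1$, note that $H_0(\cI)=0$ and $H_1(\cI_m)=H_1(\Mod_m^1[\ell])$. Filter $B(\cI,\one)$ by the bar degree $s$. The bottom term is $\cI$, and the quotient $\cI\ot\cR_+^{\ot s}[s]$ has no homology in degrees $\leq s$. Hence $X_{m,0}(\cI)=0$, and $X_{m,1}(\cI)$ is a quotient of $H_1(\Mod_m^1[\ell])$. Hain \cite[Proposition 5.2]{Hai} proved that this rational homology group vanishes for $m\geq3$.
\end{proof}

\subsection{Tameness of free modules (Step 3)}

We use induction on $j$, treating all $r$ and $W$ at once. Consider the exact sequence of right $\cR$--modules
\[0\to W\ot\cI\to W\ot\cR\to W\ot\cA\to0.\]
By Proposition~\ref{prop:tame}(a), it is enough to show that the two outer terms are $(r+\frac72j)$--tame in degree $j$.

By \eqref{eq:freeA}, the module $W\ot\cA$ is the sequence $\{I_n(W)\}$ in degree $0$. The homology of $D_a(W\ot\cA)_n$ consists of the cokernel of $\Phi_aI_n(W)\to\Phi_aI_{n+1}(W)$ in degree $0$ and its kernel in degree $1$. So Theorem~\ref{thm:induced} says that $W\ot\cA$ is $r$--tame in every degree.

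Next, $B(W\ot\cI,\one)=W\ot B(\cI,\one)$. The generators of $W\ot\cI$ in degree $d$ are therefore the representations
\[W'=W\ot X_{m,d}(\cI)\]
of the groups $G_{r+m}$. By Step 2, we may assume that $d\geq1$ and $m\leq\frac72d$. If $d\leq j$, then $0\leq j-d<j$, so by induction $W'\ot\cR$ is $t$--tame in degree $j-d$ for
\[t=r+m+\tfrac72(j-d)\leq r+\tfrac72j.\]
Proposition~\ref{prop:tame}(b) now shows that $W\ot\cI$ is $(r+\frac72j)$--tame in degree $j$. For $j=0$ there are no nonzero generators with $d\leq j$, so the argument also covers the start of the induction.\qed

\subsection{Tameness of $M$ (Step 4)}

Let $d\leq j$. By Step 1, a nonzero generator $X_{m,d}(M)$ has $m\leq 2d$. By Step 3, the module $X_{m,d}(M)\ot\cR$ is $t$--tame in degree $j-d$ for $t=m+\frac72(j-d)\leq\frac72j$. Step 4 follows from Proposition~\ref{prop:tame}(b).\qed

\begin{proof}[Proof of Theorem 1]
We have $V_g=H_k(M_g)$, so the weight bound is Step 4 in degree $k$. If $g\geq 2a+\frac72(k+1)$, then Step 4 in degrees $k$ and $k+1$ shows that
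\[H_k(D_a(M)_g)=H_{k+1}(D_a(M)_g)=0.\]
By \eqref{eq:cone}, the map $\Phi_aV_g\to\Phi_aV_{g+1}$ is bijective.
\end{proof}

\section{Moduli spaces of curves}\label{sec:moduli}

We use the following result of Putman, and only for $g\gg k$.

\begin{theorem}[{\cite[Theorem A]{P2}}]\label{thm:putman}
Let $\Mod_{g,p}^b(\ell)$ be the kernel of the action of $\Mod_{g,p}^b$ on the mod $\ell$ homology of the uncapped surface. Then $H_k(\Mod_{g,p}^b(\ell);\Q)\to H_k(\Mod_{g,p}^b;\Q)$ is an isomorphism for $g\geq 2k^2+7k+2$.
\end{theorem}

The inclusion of a finite-index subgroup is surjective on rational homology. Consequently, if such an inclusion is an isomorphism on $H_k$, then so is the inclusion of every intermediate subgroup. Since $\Mod_{g,p}^b(\ell)\subset\Mod_{g,p}^b[\ell]$, it follows that $G_g$ acts trivially on $H_k(\Mod_{g,p}^b[\ell])$ for $g\gg k$.

\begin{proof}[Proof of Theorem 2]
We must show that $G_g$ acts trivially on $H_k(\Mod_{g,p}^b[\ell])$ for $g\geq11k+3$. This is clear for $k=0$, so let $k\geq1$.

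\emph{Surfaces with $p=0$ and $b\geq1$.} Put $a=\lfloor\frac72k\rfloor$. Since $k\geq1$, we have
\[2a+\tfrac72(k+1)\leq\tfrac{21}2k+\tfrac72\leq 11k+3.\]
By Theorem~1, the representations $H_k(\Mod_g^b[\ell])$ have weight at most $a$, and they form an $a$--monotone sequence for $g\geq11k+3$. The action is trivial for large $g$ by Theorem~\ref{thm:putman}. So Proposition~\ref{prop:pullback} shows that it is trivial for all $g\geq11k+3$.

\emph{Punctured surfaces.} Capping a boundary component with a punctured disk exhibits $\Mod_{g,p}^{b+1}$ as a central extension of $\Mod_{g,p+1}^b$ by $\Z$ \cite[Chapter 3]{FM}. The boundary twist lies in the level subgroup, so the level subgroups form such an extension too. Its Gysin sequence contains the $G_g$--equivariant exact sequence
\[H_k(\Mod_{g,p}^{b+1}[\ell])\to H_k(\Mod_{g,p+1}^b[\ell])\to H_{k-2}(\Mod_{g,p+1}^b[\ell]).\]
By induction on $p$ and $k$, the action on the outer terms is trivial. By semisimplicity, so is the action on the middle term. This covers all cases with $p+b\geq1$.

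\emph{Closed surfaces.} Point-pushing acts trivially on the homology of the closed surface. So the Birman exact sequence \cite[Chapter 4]{FM} shows that $\pi\colon\Mod_{g,1}[\ell]\to\Mod_g[\ell]$ is surjective, with kernel the genus $g$ surface group. Let $e$ be the vertical Euler class. Fiber integration gives $\pi_!(e\cup\pi^*x)=(2-2g)x$, so $\pi^*$ is injective on rational cohomology. Hence $H_k(\Mod_g[\ell])$ is an equivariant quotient of $H_k(\Mod_{g,1}[\ell])$, on whi```

The rest of the source follows, starting from the last paragraph of the proof of Theorem 2.

```latex
ch the action is trivial.
\end{proof}

\begin{proof}[Proof of Corollary 3]
Teichm\"uller space is contractible and $\Mod_g[\ell]$ acts on it properly, so $H^*(\M_g[\ell])=H^*(\Mod_g[\ell])$. In degrees at most $(g-3)/11$ this equals $H^*(\Mod_g)$ by Theorem~2. These degrees lie in Harer's stable range \cite{Har}, where the Madsen--Weiss theorem \cite{MaW} identifies $H^*(\Mod_g)$ with $\Q[\kappa_1,\kappa_2,\ldots]$.
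\end{proof}

\begin{proof}[Proof of Corollary 4]
For $g\geq2$, every finite-index subgroup of $\Sp_{2g}(\Z)$ contains a principal congruence subgroup \cite{BMS}. So a subgroup as in the statement lies between $\Mod_g[\ell]$ and $\Mod_g$ for some $\ell$. The first claim follows from Theorem~2 and the remark after Theorem~\ref{thm:putman}.

Likewise, $V$ factors through $G_g=\Sp_{2g}(\Z/\ell)$ for some $\ell$. By the transfer and Theorem~2,
\[H_k(\Mod_g;V)=\big(H_k(\Mod_g[\ell])\otimes V\big)_{G_g}=H_k(\Mod_g[\ell])\otimes V_{G_g}=0.\qedhere\]
\end{proof}

\section{Monotonicity of induced representations}\label{sec:induced}

It remains to prove the following theorem.

\begin{thmind}
Each $I_n(W)$ has weight at most $m$. The sequence $\{I_n(W)\}$ is $a$--monotone for $n\geq a$ and $a$--stable for $n\geq 2a+m$.
\end{thmind}

\subsection{Hyperbolic pairs}

A \emph{hyperbolic pair} in $E_n$ is a pair $(u,u')$ with $\langle u,u'\rangle=1$. We need a form of Witt's theorem for submodules that may be degenerate and need not be free.

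\begin{lemma}\label{lem:witt}
Let $N\subset E_n$ be any submodule. The subgroup of $G_n$ fixing $N$ pointwise acts transitively on the hyperbolic pairs in $N^\perp$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem we may assume that $\ell$ is a prime power. Then the sum of a unit and a nonunit in $\Z/\ell$ is a unit. If $u,v\in N^\perp$ and $\langle u,v\rangle$ is a unit, the symplectic transvection
\[\tau_{u,v}(x)=x+\langle u,v\rangle^{-1}\langle x,v-u\rangle\,(v-u)\]
sends $u$ to $v$. It fixes every vector orthogonal to $v-u$, and so it fixes $N$.

Let $(u,u')$ and $(v,v')$ be hyperbolic pairs in $N^\perp$. Put $w=u'$ if $\langle v,u'\rangle$ is a unit. Otherwise put $w=v'$ if $\langle u,v'\rangle$ is a unit, and put $w=u'+v'$ if it is not. In each case $\langle u,w\rangle$ and $\langle w,v\rangle$ are units, and $\tau_{w,v}\tau_{u,w}$ sends $u$ to $v$. So we may assume that $u=v$.

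Now $\langle u,u'\rangle=\langle u,v'\rangle=1$. If $\langle u',v'\rangle$ is a unit, then $\tau_{u',v'}$ fixes $u$ and sends $u'$ to $v'$. If not, put $w=u+u'$. Then $\langle u',w\rangle=-1$ and $\langle w,v'\rangle=1+\langle u',v'\rangle$ are units, and $\langle u,w\rangle=1$. So $\tau_{w,v'}\tau_{u',w}$ fixes $u$ and sends $u'$ to $v'$.
\end{proof}

Let $\Emb(m,n)$ be the set of form-preserving linear maps $E_m\to E_n$. Applying Lemma~\ref{lem:witt} to one pair at a time shows that $G_n$ acts transitively on it. In particular, the orthogonal complement of the image of such a map is isomorphic to $E_{n-m}$.

\begin{lemma}\label{lem:room}
Given $r<n$ vectors in $E_n$, there is a hyperbolic pair orthogonal to all of them.
\end{lemma}

\begin{proof}
Again we may assume that $\ell$ is a prime power. We use induction on $r$, the case $r=0$ being clear. Every vector is a multiple of a vector that has a unit coordinate, and the latter belongs to a hyperbolic pair. By Lemma~\ref{lem:witt} with $N=0$, we may therefore assume that the first vector lies in $E_1$. Now apply the inductive hypothesis to the projections of the other $r-1$ vectors to $E_1^\perp\cong E_{n-1}$.
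\end{proof}

\subsection{Monotonicity}

\begin{proof}[Proof of Theorem~\ref{thm:induced}]
The representation $I_n(W)$ is generated by vectors fixed by $G_{n,m}$. The same is then true of each of its irreducible quotients. By semisimplicity, this proves the weight bound.

We have $\Emb(m,n)=G_n/G_{n,m}$ for $n\geq m$, and $\Emb(m,n)$ is empty for $n<m$. Hence $I_n(W)=\Q[\Emb(m,n)]\otimes_{G_m}W$, and
\[\Phi_aI_n(W)=\Q\big[G_{n,a}\backslash\Emb(m,n)\big]\otimes_{G_m}W.\]
The functor $-\otimes_{G_m}W$ is exact. So it suffices to show that the map of orbit sets
\begin{equation}\label{eq:orbits}
G_{n,a}\backslash\Emb(m,n)\longrightarrow G_{n+1,a}\backslash\Emb(m,n+1)
\end{equation}
is injective for $n\geq a$ and surjective for $n\geq2a+m$. Write $z$ for the last standard hyperbolic pair of $E_{n+1}$. Then $z^\perp=E_n$, and the stabilizer of $z$ in $G_{n+1,a}$ is $G_{n,a}$.

\emph{Injectivity.} Let $f,f'\in\Emb(m,n)$, and suppose that $gf=f'$ for some $g\in G_{n+1,a}$. Put $N=E_a+f'(E_m)$. The pair $z$ is orthogonal to $E_n$, so it is orthogonal both to $N$ and to $E_a+f(E_m)$. Since $g$ carries $E_a+f(E_m)$ onto $N$, the pair $gz$ is orthogonal to $N$ as well. By Lemma~\ref{lem:witt}, some $h\in G_{n+1}$ fixes $N$ pointwise and satisfies $hgz=z$. Then $hg\in G_{n,a}$ and $hgf=f'$. So $f$ and $f'$ already lie in the same $G_{n,a}$--orbit.

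\emph{Surjectivity.} Let $f\in\Emb(m,n+1)$, and project the $2a$ basis vectors of $E_a$ orthogonally to $f(E_m)^\perp\cong E_{n+1-m}$. Since $2a<n+1-m$, Lemma~\ref{lem:room} provides a hyperbolic pair $y$ in $f(E_m)^\perp$ orthogonal to these projections. So $y$ is orthogonal to both $f(E_m)$ and $E_a$. By Lemma~\ref{lem:witt} with $N=E_a$, some $g\in G_{n+1,a}$ sends $y$ to $z$. The image of $gf$ then lies in $z^\perp=E_n$, so the orbit of $f$ is in the image of \eqref{eq:orbits}.
\end{proof}

\end{document}
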